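# Generic solvability of the three-dimensional Navier–Stokes equations up to the energy exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fursikov proved that, for a fixed initial velocity, the forces for which the three-dimensional Navier–Stokes equations have a strong solution are dense in $L^s(0,T;H^{-1})$ for $s<4/3$. We prove, on the torus, that they are dense for every $s<2$. This is the whole range below the class $L^2(0,T;H^{-1})$ of the Leray–Hopf theory. We also enlarge the range of Sohr and von Wahl in $L^s(0,T;L^q)$. The proof uses Forchheimer absorption as a feedback control, and then replaces that control by the Reynolds stress of an oscillation that is much cheaper to force.

## 1. Introduction

Let $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. Let $H$ be the space of mean-zero, divergence-free $L^2$ vector fields, $\mathbb P$ the orthogonal projection onto $H$, and $V=H\cap H^1$. We consider

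$$\partial_tu+\mathbb P\operatorname{div}(u\otimes u)-\Delta u=f,\qquad u(0)=u_0. \tag{1}$$

Any other positive viscosity reduces to this case by rescaling.

Fix $u_0\in V$ and $T>0$. Call $f\in L^2(0,T;H)$ *regular* if (1) has a strong solution $u\in L^\infty(0,T;V)\cap L^2(0,T;H^2)$. The problem of generic solvability asks in which norms the regular forces are dense.

### Previous results

- Fursikov [8] proved density in $L^s(0,T;V')$ for $1\le s<4/3$. See Temam [20, §3] for the periodic setting.
- Sohr and von Wahl [19] proved density in the norm of $L^s(0,T;L^q)$ for $2/s+3/q>4$. For $s=q$ this means $q<5/4$.

See also [17, 14]. In the scale $L^s_tW^{\sigma,q}_x$, both theorems stop at the line $2/s+3/q=4+\sigma$, beyond which the energy inequality no longer controls the nonlinear term. We know of no improvement of these exponents. Finite-dimensional corrections that make a force regular are constructed in [18, 11], but they are not asserted to be small in these norms.

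The question has gained interest from the recent construction of blowup with a smooth force [16, 15]. Cao, Chi and Nie [5] deduce from it that the forces producing breakdown are dense in $L^s_tL^q_x$ when $2/s+3/q>3$. We do not use these results.

### New results

Below, $W^{\sigma,q}$ is the Bessel potential space.

**Theorem 1.** *Let $u_0\in H$ be smooth. Let $f$ be smooth on $[0,\infty)\times\mathbb T^3$, $H$-valued, and zero for large $t$. Suppose that $1\le s<\infty$, $1<q\le2$, $\sigma\ge-1$ and*

$$\frac2s+\frac3q>3+\sigma+\max\Big\{\frac1s,\frac1q\Big\}. \tag{2}$$

*Then for every $\eta>0$ there is an $H$-valued $g\in C_c^\infty((0,\infty)\times\mathbb T^3)$ with*

$$\|g\|_{L^s(0,\infty;W^{\sigma,q})}<\eta,\qquad |\{t:g(t)\ne0\}|<\eta,$$

*such that (1) with force $f+g$ has a smooth solution on $[0,\infty)\times\mathbb T^3$.*

**Corollary 2.** *For every $u_0\in V$ and $T>0$, every $f\in L^2(0,T;H)$ is a limit of regular forces in each of the following norms:*

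1. *$L^s(0,T;V')$, for every $1\le s<2$;*
2. *$L^2(0,T;H^{-l})$, for every $l>1$;*
3. *$L^q((0,T)\times\mathbb T^3)$, for every $1<q<4/3$.*

We do not reach the endpoint $L^2(0,T;V')$, and we do not treat boundaries. By weak–strong stability, density at the endpoint would imply uniqueness of Leray–Hopf solutions for a residual set of forces.

### Method

Gautam and Mohan [9] develop dynamic programming for three-dimensional flow by adding the monotone absorption $\beta|u|^{r-1}u$ to (1). For $r>3$, absorption and diffusion dominate convection for every $\beta>0$, so strong solutions are global (see also [4, 10]).

We read the absorption as a *control* for the undamped equation. The energy inequality bounds $\beta\iint|u|^{r+1}$, so this control has norm $O(\beta^{1/(r+1)})$ in $L^{(r+1)/r}_{t,x}$. This explains the exponent $4/3$ in Corollary 2(3).

In $V'$, direct absorption is too expensive. Heuristically, an eddy of size $\ell$ and unit energy turns over in time $\ell^{5/2}$. Stopping it takes a force of size $\ell^{-3/2}$ in $V'$, which is small in $L^s_t$ only for $s<5/3$.

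We therefore proceed in two stages. In Section 3 we absorb vorticity in discrete impulses, whose sizes are paid for by the energy. In Sections 4–6 we produce each impulse by one step of convex integration at the viscous length scale. The squared $L^2_tV'$ cost of this step is, up to a small loss, *linear* in the absorbed energy.

The convex integration step follows De Lellis and Székelyhidi [7], with the Mikado flows of Daneri and Székelyhidi [6]. Gluing exact solutions and estimating their vector potentials come from [12, 3], and the commutator estimates are in the style of [13]. The smoothing in Section 5 is related to solenoidal Lipschitz truncation [2]. Replacing a control by the effect of an oscillation is also the principle of [1].

## 2. Notation and the gluing proposition

Fix $u_0$ and $f$ as in Theorem 1, and fix $0<\epsilon<1/10$. For large $N=2^J$ put

$$\tau=N^{-2},\quad L=N^{2-\epsilon},\quad L_0=N^{2-2\epsilon},\quad \lambda=\lceil N^{1+\epsilon}\rceil,\quad p=400/\epsilon .$$

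We write $X\lesssim Y$ for $X\le CY$. We write $X\lessapprox Y$ if $X\le C_\delta N^\delta Y$ for every $\delta>0$. Constants may depend on $u_0,f,\epsilon$, the exponents and the number of derivatives. They never depend on $N$, on $(t,x)$, or on the indices $n,j$ below. Since $\tau L=N^{-\epsilon}$, any quantity $\lessapprox\tau L$ tends to zero as $N\to\infty$.

Set

$$\mathcal N(u)=\partial_tu+\mathbb P\operatorname{div}(u\otimes u)-\Delta u-f,\qquad D_b=\partial_t+b\cdot\nabla,\qquad \operatorname{curl}^{-1}=(-\Delta)^{-1}\operatorname{curl}.$$

The symbol $\mathcal T$ denotes any fixed Fourier multiplier that annihilates constants and whose symbol is smooth and homogeneous of degree zero. We use $(\nabla b)_{ik}=\partial_kb_i$ and $(\operatorname{div}M)_i=\partial_kM_{ik}$.

For a vector field $Z$, let $A=A(Z)$ be the antisymmetric matrix $A_{ik}=\varepsilon_{ikl}Z_l$. Then $y=\operatorname{curl}Z$ equals $\operatorname{div}A$. For divergence-free $b$, direct differentiation gives

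$$D_by=\operatorname{div}\big(D_bA-A(\nabla b)^T\big),\qquad y\cdot\nabla b=\operatorname{div}\big((\nabla b)A\big).$$

Hence

$$D_by+y\cdot\nabla b=\operatorname{div}M_b(Z),\qquad M_b(Z):=D_bA-A(\nabla b)^T+(\nabla b)A. \tag{3}$$

Let $v,v'$ be smooth $H$-valued solutions of $\mathcal N=0$. Put $\zeta=v'-v$, $z=\operatorname{curl}^{-1}\zeta$ and $A=A(z)$. Then $\mathbb P(D_v\zeta+\zeta\cdot\nabla v')=\Delta\zeta$. So the mean-zero field $D_vz-\Delta z$ has curl $\mathbb P\operatorname{div}(A(\nabla v)^T-(\nabla v')A)$ and divergence $\operatorname{div}(z\cdot\nabla v)$. Therefore

$$D_vz-\Delta z=\mathcal T(z\otimes\nabla v)+\mathcal T(z\otimes\nabla v'). \tag{4}$$

**Proposition 3 (gluing).** *Let $v,v'$ be smooth $H$-valued solutions of $\mathcal N=0$ on a closed interval $I$ of length $\tau$, and let $N^{-6}\le m\le1$. Assume that on $I$*

$$\|\nabla^{1+k}v\|_\infty+\|\nabla^{1+k}v'\|_\infty\lessapprox LN^k\quad(k\ge0),\qquad \|z(t)\|_1\lessapprox m. \tag{5}$$

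*Then there is a smooth $H$-valued field $u$ on $I$, equal to $v$ near the left endpoint and to $v'$ near the right endpoint, such that*

$$\sup_{t\in I}\|\mathcal N(u)(t)\|_{W^{\sigma,q}}\lessapprox\lambda^{\sigma+1}N^{2+3\epsilon}m^{1/q}\qquad(\sigma\ge-1,\ 1<q\le2). \tag{6}$$

We prove this in Sections 4–6.

## 3. Absorption, and the proof of Theorem 1

Let $E=1+\|u_0\|_2+\|f\|_{L^1_tL^2_x}$.

**Lemma 4.** *Let $v(t_0)\in H$ be smooth, with*

$$\|v(t_0)\|_2\le E,\qquad\|\operatorname{curl}v(t_0)\|_p\le L_0,\qquad\|v(t_0)\|_{H^3}\le N^{31}. \tag{7}$$

*For large $N$, the solution of $\mathcal N(v)=0$ is smooth on $[t_0,t_0+4\tau]$. On this interval:*

(a) *$\|\nabla v\|_\infty\le L$, and $\|\nabla v(t')\|_2^2\le2\|\nabla v(t)\|_2^2+1$ whenever $t\le t'$.*

(b) *For $t\ge t_0+\tau$ and $k\ge0$, we have $\|v\|_{H^k}\lesssim N^k$ and $\|\nabla^{1+k}v\|_\infty\lessapprox LN^k$.*

*Proof.* Put $\omega=\operatorname{curl}v$ and $Y_k=\|\nabla^kv\|_2^2$. The energy identity gives $\|v\|_2\le2E$. As long as $\|\nabla v\|_\infty\le L$, the vorticity equation and the standard $H^k$ estimate give

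$$\tfrac d{dt}\|\omega\|_p\le L\|\omega\|_p+C,\qquad Y_k'+Y_{k+1}\le C_kLY_k+C_k. \tag{8}$$

The first inequality uses $\int(-\Delta\omega)\cdot|\omega|^{p-2}\omega\ge0$.

Since $\tau L\to0$, we get $\|\omega\|_p\le2L_0$ and $\|v\|_{H^3}\lesssim N^{31}$. The Gagliardo–Nirenberg and Calderón–Zygmund inequalities now give

$$\|\nabla v\|_\infty\lesssim\|\omega\|_p^{\frac p{p+6}}\|v\|_{H^3}^{\frac6{p+6}}\lesssim L_0N^{\epsilon/2}=LN^{-\epsilon/2}.$$

This closes the bootstrap and gives smoothness. Part (a) follows, using (8) with $k=1$.

By interpolation, $Y_{k+1}\gtrsim Y_k^{1+1/k}$. Thus (8) gives $Y_k(t)\lesssim(N^2+(t-t_0)^{-1})^k$, which is the first bound in (b). In particular $\|\nabla^{1+k'}v\|_\infty\lesssim N^{k'+3}$. Interpolating with $\|\nabla v\|_\infty\le L$ gives $\|\nabla^{1+k}v\|_\infty\lesssim LN^{k+3k/k'}$, and $k'$ is arbitrarily large. ∎

Let $\Pi$ be the nearest-point projection in $H$ onto the closed, convex, symmetric set

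$$K=\{b\in H:\|\operatorname{curl}b\|_p\le L_0\}.$$

Its Euler–Lagrange equation is $b-\Pi b=\beta\operatorname{curl}(|\omega|^{p-2}\omega)$, with $\omega=\operatorname{curl}\Pi b$ and a multiplier $\beta\ge0$. Thus $\Pi$ is one implicit time step of Forchheimer absorption acting on the vorticity. We use only its variational inequality.

Put $t_n=2n\tau$. We define solutions $v_n$ of $\mathcal N=0$ on $[t_n,t_n+4\tau]$, starting from $v_0(0)=u_0$. For $n\ge1$ let $v_n^-=v_{n-1}(t_n)$.

- If $v_n^-\in K$, set $v_n(t_n)=v_n^-$.
- Otherwise call $n$ *active* and set $v_n(t_n)=e^{N^{-20}\Delta}\Pi v_n^-$.

Neither operation increases the $L^2$ norm, and the heat semigroup preserves $K$. The $H^3$ norm of $v_n(t_n)$ is $O(N^3)$ in the first case and $O(N^{30})$ in the second. So (7) holds at every step, and all the $v_n$ exist.

Let $\mathcal A$ be the set of active indices. For $n\in\mathcal A$ put

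$$d_n=\langle v_n^--\Pi v_n^-,\Pi v_n^-\rangle=\sup_{b\in K}\langle v_n^--\Pi v_n^-,b\rangle\ge0,\qquad m_n=\frac{d_n+N^{-4}}{L_0}.$$

**Lemma 5.** *We have $\#\mathcal A\lessapprox N^{1+4\epsilon}$ and $\sum_{n\in\mathcal A}m_n\lesssim L_0^{-1}$. Moreover, for $n\in\mathcal A$,*

$$\|\operatorname{curl}^{-1}(v_n-v_{n-1})(t)\|_1\lesssim m_n\qquad(t_n\le t\le t_{n+1}).$$

*Proof.* At an active time, the energy $\frac12\|\cdot\|_2^2$ drops by at least $d_n$. Adding the energy identities gives

$$\sum_{n\in\mathcal A}d_n+\sum_{n\ge0}\int_{t_n}^{t_{n+1}}\|\nabla v_n\|_2^2\,dt\le E^2. \tag{9}$$

Let $n$ be active and $\omega=\operatorname{curl}v_n^-$. By Lemma 4(b), for every $k\ge2$,

$$L_0<\|\omega\|_p\lesssim\|\omega\|_\infty\lesssim\|\omega\|_2^{1-\frac3{2k}}\,N^{\frac{3(k+1)}{2k}}.$$

Hence $N^{1-4\epsilon}=L_0^2N^{-3}\lessapprox\|\omega\|_2^2$. By Lemma 4(a),

$$N^{-1-4\epsilon}\lessapprox\int_{t_{n-1}}^{t_n}\|\nabla v_{n-1}\|_2^2\,dt.$$

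With (9), this proves the first two assertions.

For any smooth vector field $\phi$, the formula for $d_n$ gives

$$|\langle\operatorname{curl}^{-1}(v_n^--\Pi v_n^-),\phi\rangle|=|\langle v_n^--\Pi v_n^-,\operatorname{curl}^{-1}\phi\rangle|\le\frac{d_n}{L_0}\|\mathbb P\phi\|_p\lesssim m_n\|\phi\|_p .$$

The heat smoothing changes the vector potential by $O(N^{-10})$ in $L^2$. Thus $z=\operatorname{curl}^{-1}(v_n-v_{n-1})$ satisfies $\|z(t_n)\|_{p'}\lesssim m_n$, where $p'=p/(p-1)$.

Transport–diffusion by a divergence-free field contracts $L^{p'}$, and $\mathcal T$ is bounded on $L^{p'}$. By (4), Lemma 4(a) and Gronwall's inequality, $\|z(t)\|_{p'}\le e^{C\tau L}\|z(t_n)\|_{p'}\lesssim m_n$. ∎

**Proof of Theorem 1.** For $n\ge1$ let $I_n=[t_n+\tau,t_{n+1}]$. If $n$ is inactive, then $v_{n-1}=v_n$ on $I_n$, and we let $u$ be this field. If $n$ is active, Lemmas 4 and 5 verify (5) with $m=m_n$, and we let $u$ on $I_n$ be the field of Proposition 3 joining $v_{n-1}$ to $v_n$. Put $u=v_0$ before $I_1$, and $u=v_n$ between $I_n$ and $I_{n+1}$.

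Then $u$ is smooth and solves (1) with force $f+g$, where $g=\mathcal N(u)$. The force $g$ is supported in the finitely many active intervals, whose total length is $\lessapprox N^{-1+4\epsilon}$.

By Lemma 5 and Hölder's inequality,

$$\Big(\sum_{n\in\mathcal A}m_n^{s/q}\Big)^{1/s}\lessapprox L_0^{-1/q}\,N^{(1+4\epsilon)(1/s-1/q)_+}.$$

Therefore (6) gives

$$\|g\|_{L^sW^{\sigma,q}}\lessapprox\lambda^{\sigma+1}N^{2+3\epsilon}\tau^{1/s}\Big(\sum_{n\in\mathcal A} m_n^{s/q}\Big)^{1/s}\lessapprox N^{3+\sigma+\max\{1/s,1/q\}-2/s-3/q+(\sigma+10)\epsilon}.$$

By (2), the exponent is negative for small $\epsilon$. Let $N\to\infty$. ∎

**Proof of Corollary 2.** We may assume that $f$ is smooth and compactly supported in time. The local strong solution is then smooth at some small time $t_0>0$. Apply Theorem 1 from that time.

Condition (2) holds for $\sigma=-1$, $q=2$, $s<2$. It holds for $\sigma=-1$, $s=2$, $q<2$, and $W^{-1,q}\subset H^{-l}$ when $q$ is close to $2$. Finally, it holds for $\sigma=0$, $s=q<4/3$. ∎

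## 4. Material derivatives

From now on we assume (5). After translating time, $I=[0,\tau]$. Let $D=D_v$, and let $X_t$ be the flow of $v$ with $X_0=\mathrm{id}$. It preserves volume and is $2$-bi-Lipschitz for large $N$. Define the pointwise quantities

$$[F]_i=\sum_{i'=0}^i\tau^{i'}|D^{i'}F|\qquad(i=0,1,2).$$

They satisfy $[F_1F_2]_i\lesssim[F_1]_i[F_2]_i$.

Call a smooth field $F$, depending on $N$, *tame* if for each $i\ge0$ there is a $B$ such that $\|\partial_t^i\nabla^kF\|_\infty\lessapprox N^{B+k}$ for all $k$. Tameness is preserved by sums, products, derivatives, $\mathcal T$ and $\operatorname{curl}^{-1}$. By (5) and the equation, $v$ and $v'$ are tame.

Let $\kappa(x)=c_N(N^{-10}+|x|)^{-3}$ on $\mathbb T^3$, where $c_N\sim1/\log N$ is chosen so that $\int\kappa=1$. One of $|x'|$ and $|x-x'|$ is at least $|x|/2$, so $\kappa*\kappa\le16\kappa$.

Let $P_j$, $j\ge0$, be smooth Littlewood–Paley projections to frequencies of size $2^j$, whose sum is the identity on mean-zero fields. For a Schwartz function $G$ on $\mathbb R^3$, write $G_j=2^{3j}G(2^j\cdot)$ and $G_j^\sharp=\sum_{k\le2}|x|^k|\nabla^kG_j|$. Finally, decompose $\psi=\operatorname{curl}^{-1}v$ as $\sum_{j=0}^J\psi_j$, with $\psi_j=P_j\psi$ for $j<J$ and $\psi_J=\sum_{j\ge J}P_j\psi$.

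**Lemma 6.** *Let $i\le2$.*

(a) *$[G_j*F]_i\lessapprox G_j^\sharp*[F]_i$. For $i\le1$, this also holds with $v$ replaced by any divergence-free $b$ with $\|\nabla b\|_\infty\lessapprox N^2$.*

(b) *If $F$ is tame, then $[\mathcal TF]_i+N^{-1}[\nabla F]_i\lessapprox\kappa*[F]_i+N^{-100}$.*

(c) *$|\nabla^k\psi_j|\lessapprox L2^{j(k-2)}$ for all $k\ge0$. For $k=0,1$, the same bound holds for $[\nabla^k\psi_j]_2$.*

*Proof.* In Lagrangian coordinates,

$$(G_j*F)(t,X_ta)=\int_{\mathbb R^3}G_j(X_ta-X_ta')\,F(t,X_ta')\,da'.$$

The first two time derivatives of $X_ta-X_ta'$ are bounded by $|X_ta-X_ta'|$ times $\|\nabla v\|_\infty$ and $\|\nabla Dv\|_\infty$, respectively. Differentiating in $t$ proves (a) for $i\le1$. It proves (a) for $i=2$ once we know that $\|\nabla Dv\|_\infty\lessapprox N^4$. Only derivatives of $F$ along trajectories are used.

For (b), fix $0<\delta<1$. The operators $\mathcal TP_j$ and $2^{-j}\nabla P_j$ have kernels of the form $G_j$. For $2^j\le N^{1+\delta}$, the periodization of $G_j^\sharp$ is $\lesssim(2^{-j}+|x|)^{-3}\lessapprox\kappa$, and there are $O(\log N)$ such $j$. By tameness, the sum over $2^j>N^{1+\delta}$ and its space-time derivatives are smaller than every power of $N^{-1}$. So (b) follows from (a) for the same $i$.

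The equation gives

$$\nabla Dv=\Delta\nabla v+\mathcal T(\nabla v\otimes\nabla v)+\nabla f,\qquad D\nabla v=\nabla Dv-(\nabla v)^2. \tag{10}$$

By (b) with $i=0$, we get $\|\nabla Dv\|_\infty\lessapprox N^4$. This completes (a) and (b).

Applying (b) to (10) with $i=0$, and then with $i=1$, gives $[\nabla v]_2\lessapprox L$. Here $[\nabla f]_1\lessapprox1$, because $\|v\|_\infty\lessapprox L$. Since $\nabla^kP_j\psi=2^{j(k-2)}G_j*\nabla v$ for a suitable $G$, part (a) gives $[\nabla^kP_j\psi]_2\lessapprox L2^{j(k-2)}$ for all $j\ge0$.

This proves (c) for $j<J$, and by summation for $j=J$ and $k\le1$. For $j=J$ and $k\ge2$, sum the bound $|\nabla^kP_j\psi|\lesssim2^{-j}\|\nabla^kv\|_\infty$ over $j\ge J$. ∎

The lemma also holds with $v'$ in place of $v$.

## 5. A mean flow that is smooth where the stress is large

The oscillations of Section 6 require the background flow to be smooth on a length scale determined by the local size of the stress. We first identify this scale.

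**Lemma 7.** *There is a Lipschitz function $\ell:I\times\mathbb T^3\to[N^{-10},2]$, constant along the trajectories of $v$, with the following properties.*

(a) *$\ell(t,\cdot)$ is $3$-Lipschitz, $\kappa*\ell^2\lesssim\ell^2$, $\kappa*\ell\lesssim\ell$, and $\|\ell(t)\|_2^2\lessapprox m/L$.*

(b) *$[z]_1\lessapprox L\ell^2$ and $[\zeta]_1\lessapprox L\ell$.*

(c) *If $b$ is smooth and $|b-v|\lessapprox L\ell$, then $|D_b\ell|\lessapprox L\ell$ along the trajectories of $b$. In particular, $\ell$ varies along each of them by a factor of at most $2$.*

*Proof.* By (4) and Lemma 6(b),

$$\tau|Dz|\lessapprox\kappa*|z|+N^{-100}. \tag{11}$$

Hence $z^*(a)=\sup_{t\in I}|z(t,X_ta)|$ satisfies

$$\|z^*\|_1\le\|z(0)\|_1+\int_I\|Dz\|_1\,dt\lessapprox m.$$

Call a pair $(a',r)\in\mathbb R^3\times[0,\infty)$ *heavy* if $\int_{B(a',r)}z^*\ge Lr^5$. Every pair with $r=0$ is heavy. For large $N$, no pair with $r\ge1$ is heavy, because the integral is then $\lessapprox r^3$. Define

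$$\ell_0(a)=\sup\{r-|a-a'|:(a',r)\text{ is heavy}\}.$$

This function is periodic and $1$-Lipschitz, with values in $[0,1]$.

If $\ell_0(a)>N^{-10}$, choose a heavy pair with $r-|a-a'|\ge\ell_0(a)/2$. Then

$$L\ell_0(a)^2\le4Lr^2\le4r^{-3}\int_{B(a,2r)}z^*\lessapprox(\kappa*z^*)(a).$$

So $\|\ell_0\|_2^2\lessapprox m/L+N^{-20}\lesssim m/L$. Now put

$$\ell_1=\big(\ell_0^2+\kappa*\ell_0^2+N^{-20}\big)^{1/2},\qquad \ell(t,X_ta)=\ell_1(a).$$

By Minkowski's inequality, $\ell_1$ is $\sqrt2$-Lipschitz. Also $\kappa*\ell_1^2\lesssim\ell_1^2$. Part (a) follows because $X_t$ is volume preserving and $2$-bi-Lipschitz, and because $(\kappa*\ell)^2\le\kappa*\ell^2$.

For (b), let $x=X_ta$ and $r=\ell(t,x)$. Since $r>\ell_0(a)$, the pair $(a,r)$ is not heavy, so $\int_{B(x,r/2)}|z(t)|\le Lr^5$. By Lemma 6(b), $\|\nabla^2z\|_\infty\lessapprox L$. Taylor's formula and the equivalence of norms on affine functions give

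$$|z(t,x)|+r|\nabla z(t,x)|\lesssim r^{-3}\int_{B(x,r/2)}|z(t)|+r^2\|\nabla^2z\|_\infty\lessapprox Lr^2.$$

With (11), this gives $[z]_1\lessapprox L\ell^2$ and $|\zeta|\lessapprox L\ell$. Solving for the pressure difference gives

$$D\zeta=\Delta\zeta-\zeta\cdot\nabla v'+\mathcal T\big(\zeta\cdot\nabla(v+v')\big).$$

Lemma 6(b) and part (a) then yield $\tau|D\zeta|\lessapprox L\ell$.

For (c), note that $\ell$ is transported by $v$ and is $3$-Lipschitz in space. Its rate of change along a trajectory of $b$ is therefore at most $3|b-v|$. Conclude by Gronwall's inequality. ∎

Fix a smooth $\vartheta:[0,1]\to[0,1]$ that equals $1$ near $0$ and $1$, vanishes on $[1/3,2/3]$, and is monotone on each half of $[0,1]$. Put

$$\theta(t)=N^{-2\vartheta(t/\tau)},\qquad h=\theta\ell.$$

Then $|\theta^{(i)}|\lessapprox\tau^{-i}\theta$ and $h\ge N^{-12}$. Also $h=\ell$ on the middle third of $I$, and $h\le2N^{-2}$ near the endpoints. The bounds of Lemma 7(a) hold for $h$. The lower bound on $h$ absorbs the errors $N^{-100}$ in all later uses of Lemma 6(b).

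Let $\varphi\ge0$ be a mollifier supported in $B(0,1/12)$. Let $\Theta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $0\le j\le J$ define

$$\chi_j=\varphi_j*\Theta(2^jh)=\int\varphi_j(\,\cdot-X_ta)\,\Theta\big(2^j\theta(t)\ell_1(a)\big)\,da .$$

The last formula shows that $\chi_j$ is smooth and tame. Since $h$ is $3$-Lipschitz,

$$\chi_j=0\ \text{ where }2^jh<\tfrac34,\qquad\chi_j=1\ \text{ where }2^jh>3. \tag{12}$$

Since $D\ell=0$, we have $[\Theta(2^jh)]_2\lessapprox1$. Lemma 6(a) then gives

$$[\nabla^k\chi_j]_2\lessapprox2^{jk}. \tag{13}$$

**Lemma 8.** *There are tame fields $\bar u,\bar y,R$, with $\bar u,\bar y$ taking values in $H$ and $R$ a symmetric matrix, such that $\bar u=v$ near $t=0$, $\bar u=v'$ near $t=\tau$, and*

$$\mathcal N(\bar u)=\mathbb P\operatorname{div}R-\Delta\bar y.$$

*They satisfy:*

(a) *$|\nabla^{1+k}\bar u|\lessapprox LN^k$ for $k\ge0$, $|\nabla^2\bar u|\lessapprox L/h$, and $|\bar u-v|\lessapprox L\ell$.*

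(b) *$|R|+h|\nabla R|+\tau|D_{\bar u}R|\lessapprox N^4h^2$.*

(c) *$|\nabla\bar y|\lessapprox L$, and $\bar y=0$ where $Nh<1/4$.*

*Proof.* **Step 1: removing the scales below $h$.** Put

$$Z=-\sum_{j=0}^J\chi_j\psi_j,\qquad y=\operatorname{curl}Z,\qquad\tilde v=v+y=\operatorname{curl}\sum_{j=0}^J(1-\chi_j)\psi_j .$$

By (12), the first sum involves only $2^j\ge3/(4h)$, and the second only $2^j\le3/h$. Lemma 6(c) and (13) give

$$[Z]_2\lessapprox Lh^2,\quad[\nabla Z]_2\lessapprox Lh,\quad|\nabla^{2+k}Z|\lessapprox LN^k,\quad|\nabla^2\tilde v|\lessapprox L/h. \tag{14}$$

Moreover, $Z=0$ where $Nh<3/4$, and in particular near the endpoints of $I$.

By (3), we have $\mathcal N(\tilde v)=\mathbb P\operatorname{div}M-\Delta y$, where

$$M=M_v(Z)+y\otimes y,\qquad\operatorname{div}M=Dy+y\cdot\nabla\tilde v.$$

From (14) and $[\nabla v]_1\lessapprox L$,

$$[M]_1+h|\operatorname{div}M|\lessapprox N^4h^2. \tag{15}$$

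Define $\mathcal RF=\nabla\Delta^{-1}\mathbb PF+(\nabla\Delta^{-1}\mathbb PF)^T$. This matrix is symmetric, and $\operatorname{div}\mathcal RF=\mathbb PF$. Both $\mathcal R\operatorname{div}$ and $\nabla\mathcal R$ are operators of type $\mathcal T$. By Lemmas 6(b) and 7(a), the bound (15) implies that $S=\mathcal R\operatorname{div}M$ satisfies

$$|S|+h|\nabla S|+\tau|D_vS|\lessapprox N^4h^2. \tag{16}$$

Repeat this step for $v'$, using the function $\ell'$ obtained by transporting $\ell_1$ along $v'$. It satisfies Lemma 7(a), and $\ell/2\le\ell'\le2\ell$ by Lemma 7(b),(c). We obtain $Z',y',\tilde v',S'$ satisfying (14) and (16), with material derivatives taken along $v'$.

**Step 2: passing from $\tilde v$ to $\tilde v'$.** Let $\alpha(t)\in[0,1]$ be a fixed smooth function of $t/\tau$, equal to $0$ on $[0,\tau/3]$ and to $1$ on $[2\tau/3,\tau]$. Put

$$\bar u=(1-\alpha)\tilde v+\alpha\tilde v',\qquad\bar y=(1-\alpha)y+\alpha y',$$

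$$\tilde z=z+Z'-Z,\qquad\tilde\zeta=\operatorname{curl}\tilde z=\tilde v'-\tilde v.$$

Then

$$\mathcal N(\bar u)=(1-\alpha)\mathcal N(\tilde v)+\alpha\mathcal N(\tilde v')+\mathbb P\operatorname{div}M'',\qquad M''=\dot\alpha A(\tilde z)-\alpha(1-\alpha)\tilde\zeta\otimes\tilde\zeta.$$

The field $M''$ is supported in the middle third of $I$, where $h=\ell$. There, Lemma 7(b), (14) and the identity $D_v=D_{v'}-\zeta\cdot\nabla$ give

$$[\tilde z]_1\lessapprox Lh^2,\qquad[\tilde\zeta]_1\lessapprox Lh,\qquad|\nabla\tilde\zeta|\lessapprox L.$$

So $M''$ satisfies (15), and $S''=\mathcal R\operatorname{div}M''$ satisfies (16). Set

$$R=(1-\alpha)S+\alpha S'+S''.$$

We have $|\bar u-v|\lessapprox Lh$ on $[0,2\tau/3]$, and $|\bar u-v'|\lessapprox Lh$ on $[\tau/3,\tau]$. By the gradient bound in (16), the material derivative of each term of $R$ can therefore be replaced by $D_{\bar u}$. This proves (b). Parts (a) and (c) follow from (14), Lemma 7(b) and the supports of $Z,Z'$. ∎

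## 6. Replacing the stress by an oscillation

We now prove Proposition 3. Write $\bar D=D_{\bar u}$.

### Mikado flows

Let $\Lambda=\{e_i\pm e_k:1\le i<k\le3\}$. The six matrices $\xi\otimes\xi$, $\xi\in\Lambda$, form a basis of the symmetric matrices, and their sum is $4\,\mathrm{Id}$. Hence there are smooth positive functions $\gamma_\xi$ near $\mathrm{Id}$ such that

$$S=\sum_{\xi\in\Lambda}\gamma_\xi(S)^2\,\xi\otimes\xi .$$

Choose disjoint closed geodesics of $\mathbb T^3$ with these six directions. In thin tubes around them, choose smooth functions $\phi_\xi$ with disjoint supports such that $\xi\cdot\nabla\phi_\xi=0$, $\phi_\xi$ has mean $0$, and $\phi_\xi^2$ has mean $1$. Let $U_\xi=\operatorname{curl}^{-1}(\phi_\xi\xi)$. All these objects are independent of $N$.

### The phase

Let $\Phi$ solve $\bar D\Phi=0$ with $\Phi(\tau/2,x)=x$. Then $\Phi-x$ is periodic, $\det\nabla\Phi=1$, and $\bar D\nabla\Phi=-\nabla\Phi\,\nabla\bar u$. Differentiating and using Lemma 8(a) and Gronwall's inequality, we get

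$$|\nabla\Phi-\mathrm{Id}|+\tau|\bar D\nabla\Phi|\lessapprox N^{-\epsilon},\qquad|\nabla^{1+k}\Phi|+|\nabla^{1+k}(\Phi^{-1})|\lessapprox N^k. \tag{17}$$

We also have $|\bar D\nabla^2\Phi|\lessapprox L|\nabla^2\Phi|+L/h$. Along a trajectory of $\bar u$ from time $\tau/2$ to time $t$, the function $h$ is at least half of its final value. This follows from Lemma 7(c) and the monotonicity of $\theta$. Since $\nabla^2\Phi=0$ at time $\tau/2$,

$$|\nabla^2\Phi|\lessapprox1/h. \tag{18}$$

This bound is the purpose of the smoothing in Section 5.

### The amplitudes

Let $\chi=\chi_J$ and $\tilde h=\varphi_J*h$. Both are tame. On the support of $\chi$ we have $Nh\ge3/4$. Hence, on that support,

$$\tfrac23h\le\tilde h\le\tfrac43h,\qquad|\nabla^k\tilde h|\lesssim N^{k-1}\ \ (k\ge1),\qquad|\nabla\chi|\lesssim1/h.$$

The last bound uses (12). By Lemma 7(c), $\tau|\bar Dh|\lessapprox h$. Lemma 6(a) with $b=\bar u$ then gives $\tau|\bar D\chi|\lessapprox1$, and $\tau|\bar D\tilde h|\lessapprox h$ on the support of $\chi$.

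Define

$$\rho=N^{4+2\epsilon}\tilde h^2,\qquad c_\xi=\chi\,\rho^{1/2}\,\gamma_\xi\big(\nabla\Phi\,(\mathrm{Id}-R/\rho)\,\nabla\Phi^T\big),\qquad\tilde\xi=(\nabla\Phi)^{-1}\xi.$$

On the support of $\chi$ we have $|R|/\rho\lessapprox N^{-2\epsilon}$. So $c_\xi$ is well defined and smooth for large $N$, and

$$\sum_\xi c_\xi^2\,\tilde\xi\otimes\tilde\xi=\chi^2(\rho\,\mathrm{Id}-R). \tag{19}$$

Iterating Lemma 6(b) gives $|\nabla^kR|\lessapprox N^{4+k}h^2$. Combining this with Lemma 8(b), (17), (18) and the chain rule, we find that $c_\xi$ is tame and

$$|c_\xi|+h|\nabla c_\xi|+\tau|\bar Dc_\xi|\lessapprox N^{2+\epsilon}h,\qquad|\nabla^kc_\xi|\lessapprox N^{2+\epsilon+k}h. \tag{20}$$

### The perturbation

Put

$$\Xi=\lambda^{-1}\sum_\xi c_\xi\,\nabla\Phi^TU_\xi(\lambda\Phi),\qquad w=\operatorname{curl}\Xi,\qquad u=\bar u+w.$$

The field $u$ is periodic, smooth and $H$-valued. It has the required values near the endpoints of $I$, because $\chi$ vanishes there.

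Since $\det\nabla\Phi=1$, we have $\operatorname{curl}(\nabla\Phi^TU_\xi(\lambda\Phi))=\lambda\phi_\xi(\lambda\Phi)\tilde\xi$. Thus $w=w_o+w_c$, where

$$w_o=\sum_\xi c_\xi\,\phi_\xi(\lambda\Phi)\,\tilde\xi,\qquad w_c=\lambda^{-1}\sum_\xi\nabla c_\xi\times\big(\nabla\Phi^TU_\xi(\lambda\Phi)\big).$$

Let $\Psi_\xi=\phi_\xi^2-1$, which has mean zero. Disjointness of the supports and (19) give

$$w_o\otimes w_o=\chi^2(\rho\,\mathrm{Id}-R)+\sum_\xi c_\xi^2\,\tilde\xi\otimes\tilde\xi\;\Psi_\xi(\lambda\Phi).$$

We have $\mathbb P\operatorname{div}(\chi^2\rho\,\mathrm{Id})=0$ and $\tilde\xi\cdot\nabla[\Psi_\xi(\lambda\Phi)]=0$. Using (3) and Lemma 8, we obtain

$$\mathcal N(u)=\mathbb P\operatorname{div}Q+\mathbb P\sum_\xi F_\xi\,\Psi_\xi(\lambda\Phi), \tag{21}$$

where $F_\xi=\operatorname{div}(c_\xi^2\,\tilde\xi\otimes\tilde\xi)$ and

$$Q=(1-\chi^2)R-\nabla\bar y-\nabla w+M_{\bar u}(\Xi)+(w\otimes w-w_o\otimes w_o).$$

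### Pointwise bounds

Let $\mu=N^2\min\{Nh,(Nh)^2\}$. We claim that

$$|Q|+N^{-1}|F_\xi|\lessapprox N^{2\epsilon}\mu. \tag{22}$$

The term $(1-\chi^2)R$ is supported where $Nh\le3$. There it is $\lessapprox N^4h^2\lesssim\mu$.

All other terms are supported where $Nh\ge1/4$. There $\mu$ is comparable to $N^3h$, and $N^2\lesssim\mu$. By Lemma 8(c), (17), (18) and (20):

- $|\nabla\bar y|\lessapprox N^2$.
- $|\nabla w|\lesssim|\nabla^2\Xi|\lessapprox\lambda N^{2+\epsilon}h\lesssim N^{3+2\epsilon}h$.
- $|M_{\bar u}(\Xi)|\lessapprox|\bar D\Xi|+L|\Xi|\lessapprox\lambda^{-1}N^{4+\epsilon}h\le N^3h$, because $\bar D[U_\xi(\lambda\Phi)]=0$.
- $|w_o|\lessapprox N^{2+\epsilon}h$ and $|w_c|\lessapprox N$, so $|w\otimes w-w_o\otimes w_o|\lessapprox N^{3+\epsilon}h$.
- $|F_\xi|\lesssim|c_\xi||\nabla c_\xi|+c_\xi^2|\nabla^2\Phi|\lessapprox N^{4+2\epsilon}h$.

This proves (22).

### The oscillatory term

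Let $\nu\in\mathbb Z^3$ with $|\nu|\le N$. The change of variables $a=\Phi(t,x)$ gives

$$\int F_\xi\,\Psi_\xi(\lambda\Phi)\,e^{-\mathrm i\nu\cdot x}\,dx=\int\big(F_\xi e^{-\mathrm i\nu\cdot x}\big)\circ\Phi^{-1}(a)\;\Psi_\xi(\lambda a)\,da .$$

By (17) and the tameness of $F_\xi$, the $k$th derivatives of the first factor on the right are $\lessapprox N^{B+k}$, with $B$ independent of $k$. The second factor contains only frequencies of size at least $\lambda$. So the integral is $\lessapprox N^{B-k\epsilon}$ for every $k$.

Thus the frequencies below $N$ are negligible. The multiplier theorem, applied to the remaining frequencies, gives

$$\|F_\xi\Psi_\xi(\lambda\Phi)\|_{W^{-1,q}}\lesssim N^{-1}\|F_\xi\|_q+N^{-100}. \tag{23}$$

### Conclusion

For $1<q\le2$ we have $\mu\le N^2(Nh)^{2/q}$. By Lemma 7(a),

$$\|\mu\|_q\le N^2\big(N^2\|h\|_2^2\big)^{1/q}\lessapprox N^2(N^\epsilon m)^{1/q}.$$

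Since $m\ge N^{-6}$, (21)–(23) give

$$\|\mathcal N(u)\|_{W^{-1,q}}\lessapprox N^{2+3\epsilon}m^{1/q}.$$

This is (6) for $\sigma=-1$.

Finally, the formula for $u$ gives $\|\mathcal N(u)\|_{W^{k,q}}\lessapprox N^B\lambda^{k+1}$, with $B$ independent of $k$. Interpolate between $W^{-1,q}$ and $W^{k,q}$, with weight $(\sigma+1)/(k+1)$ on the latter. This yields (6) up to a factor $N^{(B+6)(\sigma+1)/(k+1)}$. Since $k$ is arbitrary, (6) follows.

This proves Proposition 3, and with it Theorem 1. ∎
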